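\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\T{\mathbb T}\def\K{\mathbb K}
\def\la{\langle}\def\ra{\rangle}\def\pa{\partial}\def\nb{\nabla}
\def\eps{\epsilon}\def\vr{\varrho}\def\al{\alpha}\def\ka{\kappa}
\def\cX{\mathcal X}\def\cY{\mathcal Y}\def\cT{\mathcal T}\def\cF{\mathcal F}
\def\RE{\operatorname{Re}}\def\IM{\operatorname{Im}}

\begin{document}
\title[Landau damping for thick sprays]{Landau damping, monokinetic relaxation, and global solutions for the inviscid thick spray equations with weak drag}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the thick spray equations, which couple a Vlasov equation to the compressible Euler equations through the volume fraction, the pressure gradient and a drag of strength $\nu$. There is no viscosity and no diffusion in velocity. On the circle, we prove that analytic perturbations of a homogeneous spray, of size independent of $\nu\in(0,1]$, give global analytic solutions. Sound waves decay at a rate independent of $\nu$ up to time $1/\nu$, after which the spray relaxes to a monokinetic state. For $\nu=0$ we prove nonlinear Landau damping and scattering for irrotational data in every dimension. In particular, no shock forms, however weak the drag.
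\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We consider the thick spray equations of Dukowicz \cite{Duk} and O'Rourke \cite{OR} on $\T^d_x\times\R^d_v$, where $\T=\R/2\pi\mathbb Z$. They describe droplets carried by an inviscid barotropic gas, when the volume of the droplets cannot be neglected:
\begin{equation}\label{TS}
\begin{cases}
\pa_t(\al\vr)+\nb\cdot(\al\vr u)=0,\\
\pa_t(\al\vr u)+\nb\cdot(\al\vr u\otimes u)+\al\nb p(\vr)=\nu(j-nu),\\
\pa_tf+v\cdot\nb_xf+\nb_v\cdot\big[\big(\nu(u-v)-\nb p(\vr)\big)f\big]=0,\\
n=\int f\,dv,\qquad j=\int vf\,dv,\qquad \al=1-n.
\end{cases}
\end{equation}
Here $\vr$, $u$ and $\al$ are the density, velocity and volume fraction of the gas, $f\ge0$ is the distribution function of the droplets, and $\nu\ge0$ is the drag coefficient. The material of the droplets has density $1$. Write $\bar\phi$ for the average of $\phi$ over the torus. Smooth solutions conserve
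\begin{itemize}
\item the masses $\overline{\al\vr}$ and $\bar n$ of the two phases;
\item the total momentum $\overline{\al\vr u+j}$.
\end{itemize}
Given $\vr_*>0$ and a profile $f_*(v)$ with $\nu\int vf_*\,dv=0$, there is a homogeneous solution
\begin{equation}\label{hom}
\vr=\vr_*,\qquad u=0,\qquad f=e^{d\nu t}f_*(e^{\nu t}v).
\end{equation}
It is steady if $\nu=0$. If $\nu>0$, it cools to a Dirac mass in velocity.

Two mechanisms threaten its stability. The first is \textbf{shock formation}: if $f=0$ and $d=1$, small nonconstant periodic solutions break down for genuinely nonlinear pressure laws \cite{Lax}. The second is a \textbf{loss of derivatives}. The force $-\nb p$ is one derivative less regular than $n$, as in the Vlasov--Benney equation \cite{JN,HR}, whereas the Vlasov--Poisson force is one derivative more regular.

Local classical solutions for thin sprays, where the coupling is through the drag alone, were built by Baranger and Desvillettes \cite{BD}. For thick sprays in a viscous gas, Ertzbischoff and Han-Kwan \cite{EH} proved local well-posedness in Sobolev spaces under a Penrose condition, and left the inviscid case open. For \eqref{TS}, Buet, Despr\'es and Desvillettes \cite{BDD} proved linear stability of monotone profiles. Buet, Despr\'es and Fournet \cite{BDF} discovered that the droplets damp linear sound waves by an analogue of \textbf{Landau damping}. Bian, Despr\'es, Fournet and Grenier \cite{BDFG} showed that sound is damped or amplified according to the slope of $f_*$ at the sound speed, and that amplification makes the linearized system ill-posed in Sobolev spaces. The nonlinear theory is described as open in \cite{Waves}.

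For the Vlasov--Poisson equation, nonlinear Landau damping was proved by Mouhot and Villani \cite{MV}; see also \cite{BMM,GNR}. Weak Fokker--Planck collisions were added by Bedrossian \cite{B17}, and, for data of size independent of the collision frequency, by Bedrossian, Zhao and Zi \cite{BZZ}. In those two papers friction comes with diffusion in velocity, which keeps the background warm and enhances the dissipation. In \eqref{TS} the friction acts alone, and it eventually switches phase mixing off. This leads to the following problem.

\smallskip
\emph{Does Landau damping hold for the nonlinear system \eqref{TS}? Does it give global smooth solutions for perturbations of \eqref{hom} whose size is independent of $\nu$?}

\subsection{Main results}
Fourier coefficients in $x$ are normalized by $\hat\phi_0=\bar\phi$, and $\hat g_k(\eta)=\int g_k(v)e^{-i\eta\cdot v}dv$, where $g_k(v)$ is the $k$th coefficient of $g(\cdot,v)$. Set $\la k\ra=1+|k|$ and $\la k,\eta\ra=1+|k|+|\eta|$. For $\hat g_k\in C^{d+3}$, put $|\hat g|_*=\max_{|\ell|\le d+3}|\pa_\eta^\ell\hat g|$, and define
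\[
\|\phi\|_\lambda=\sup_ke^{\lambda|k|}|\hat\phi_k|,\qquad
\|g\|_\lambda=\sup_{k,\eta}e^{\lambda(|k|+|\eta|)}|\hat g_k(\eta)|_*.
\]
We assume throughout that $p$ is real analytic near $\vr_*$, with $c^2=p'(\vr_*)>0$, and that
\[
f_*\ge0,\qquad n_*=\int f_*\,dv\in(0,1),\qquad \|f_*\|_{\lambda_0}<\infty\quad\text{for some }\lambda_0\in(0,1].
\]
Put $\al_*=1-n_*$ and $m_*=\al_*\vr_*$. The size of the data $(\vr_{\rm in},u_{\rm in},f_{\rm in})$, with $f_{\rm in}\ge0$, is
\[
\eps=\|\vr_{\rm in}-\vr_*\|_{\lambda_0}+\|u_{\rm in}\|_{\lambda_0}+\|f_{\rm in}-f_*\|_{\lambda_0}.
\]
An \emph{analytic solution} is a classical solution that is real analytic in $(x,v)$ at each time. The conservation laws determine the constants
\[
\vr_\infty=\overline{\al\vr}\big/\bar\al,\qquad u_\infty=\overline{\al\vr u+j}\big/\overline{\al\vr+n}.
\]

\begin{thm}\label{thm1}
Let $d=1$ and $\vr_*\ne1$. Let $f_*$ be even, with $vf_*'(v)<0$ for $v\ne0$. There are $\eps_0,\lambda,C>0$, independent of $\nu$, with the following property. For every $\nu\in(0,1]$ and all data with $\eps\le\eps_0$, the system \eqref{TS} has a global analytic solution, which satisfies for all $t\ge0$:

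\noindent(1) Landau damping:
\begin{align}
\|\vr-\vr_\infty\|_{L^\infty}+\|u-\bar u\|_{L^\infty}&\le C\eps\,e^{-\lambda\min\{t,1/\nu\}}e^{-\lambda\nu t},\label{LD1}\\
\|n-\bar n\|_{L^\infty}&\le C\eps\,e^{-\lambda\min\{t,1/\nu\}}.\label{LD2}
\end{align}
(2) Monokinetic relaxation:
\begin{equation}\label{mono}
|\bar u-u_\infty|^2+\iint|v-u_\infty|^2f\,dv\,dx\le Ce^{-\lambda\nu t}.
\end{equation}
Moreover, $n(t,x+u_\infty t)$ converges uniformly as $t\to\infty$.
\end{thm}

The second result concerns the frictionless system. For $b\ge1$ and $|\omega|=1$, define
\[
D_b(\zeta,\omega)=\al_*\Big(1+\frac{\zeta^2}{b^2c^2}\Big)+\vr_*\zeta^2\int_0^\infty e^{-\zeta\xi}\,\xi\hat f_*(\xi\omega)\,d\xi .
\]

\begin{thm}\label{thm2}
Let $d\ge1$ and $\nu=0$. Assume the Penrose condition
\begin{equation}\label{Pen}
D_1(\zeta,\omega)\ne0\qquad\text{for }\RE\zeta\ge0,\ |\omega|=1.
\end{equation}
There are $\eps_0,\lambda,C>0$ such that, if $\eps\le\eps_0$ and $u_{\rm in}$ is irrotational, then \eqref{TS} has a global analytic solution with
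\[
|\hat\vr_k|+|\hat u_k|+|\hat n_k|+|\hat j_k|\le C\eps\,e^{-\lambda|k|(1+t)}\qquad(k\ne0).
\]
Furthermore, there is $f_\infty$ with $\|f(t,x+tv,v)-f_\infty(x,v)\|_\lambda\le C\eps e^{-\lambda t}$.
\end{thm}

\begin{rem}
Maxwellians of any temperature and any volume fraction $n_*\in(0,1)$ satisfy the hypotheses on $f_*$ in both theorems; see Lemma \ref{lem-pen}. We know of no earlier global result for \eqref{TS} near these states. The table compares the results.
\begin{center}\small
\begin{tabular}{|l|l|l|l|}\hline
&Gas&Equations&Conclusion\\\hline
\cite{EH}&viscous&nonlinear&local existence, Sobolev data\\
\cite{BDD,BDF,BDFG}&inviscid&linearized&stability, damping, ill-posedness\\
This paper&inviscid&nonlinear&global damping, analytic data\\\hline
\end{tabular}
\end{center}
\end{rem}

\begin{rem}\label{rem-2d}
Estimate \eqref{LD1} is false for $d\ge2$, because drag creates vorticity. Let $f_*$ be the Maxwellian of temperature one, and take $\vr_{\rm in}=\vr_*$, $u_{\rm in}=0$, $f_{\rm in}=f_*(1+\eps\cos x_1\sin v_2)$. The solution has $\vr=\vr_*$, $n=n_*$ and $u=u_2(t,x_1)e_2$, with $m_*\pa_tu_2=\nu(j_2-n_*u_2)$. Duhamel's formula for $\int v_2f\,dv_2$ gives, at $k=e_1$,
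\[
\hat j_2=c'\eps e^{-\nu t-s^2/2}+O\Big(\nu t\sup_{[0,t]}|\hat u_2|\Big),\qquad s=\frac{1-e^{-\nu t}}\nu,\quad c'>0.
\]
For small $\nu$, therefore, $|\hat u_2|$ is comparable to $\nu\eps$ at $t=\nu^{-1/2}$.
\end{rem}

\subsection{Main ideas}
We split time at $T=\nu^{-1}\log B$, where $B$ is a large constant.

\subsubsection{The warm stage}
We straighten the damped free flow by the time change $s=(1-e^{-\nu t})/\nu$, which was used for Fokker--Planck collisions in \cite{B17,BZZ}. We then work with gliding analytic weights of decreasing radius, as in \cite{MV,BMM,GNR}.

Landau damping gives the $k$th sound mode a decay rate proportional to $|k|$. This gains one derivative, so the quasilinear Euler terms become perturbative. The pressure coupling makes echoes strong: one echo at time $s$ amplifies by about $\eps s$, with no gain in the wave number. But the radius drops enough between two resonances to give a factor $e^{-c\sqrt s}$. A contraction argument then reaches time $T$.

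\subsubsection{The cold stage}
At time $T$, the macroscopic fields are analytic in a strip of width $c/\nu$, and we arrange that $c$ does not depend on $B$. This width pays for the remaining loss of derivatives, whose coefficient decays as the spray cools. We use a multiphase description of the droplets, as in \cite{Gr,BEH}, but with \emph{complex} velocity labels. Shifting the contour of integration in the label retains the phase mixing gained before time $T$.

The limiting volume fraction need not be constant, so sound travels forever in a nonuniform medium. We handle this with a variable symmetrizer, an exponentially shrinking radius as in \cite{LO}, and a compensating functional as in \cite{SK}.

\subsubsection{Further discussion}
The hypothesis $\vr_*\ne1$ is used only in Lemma \ref{lem-SK}. If the two materials have equal density, linear sound waves in the cold mixture create no slip, and drag does not damp them. We do not address non-analytic data, or global existence when $d\ge2$ and $\nu>0$.

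\section{The working system}

\subsection{The moving frame}
We first remove the mean force on the droplets. Put $m=\al\vr$ and $H'(\vr)=p'(\vr)/\vr$. We shall solve
\begin{equation}\label{MF}
\begin{cases}
\pa_tm+\nb\cdot(mu)=0,\\
\pa_tu+\nb\big(\frac12|u|^2+H(\vr)\big)=\nu\dfrac{j-nu}m-\nu\bar u,\\
\pa_tf+v\cdot\nb_xf+\nb_v\cdot[(\cF-\nu v)f]=0,\qquad\cF=-\nb p(\vr)+\nu(u-\bar u).
\end{cases}
\end{equation}
In both theorems $u$ remains irrotational. If $X''=\nu\bar u$ and $X(0)=X'(0)=0$, then
\begin{equation}\label{frame}
\vr(t,x-X),\qquad X'+u(t,x-X),\qquad f(t,x-X,v-X')
\end{equation}
solves \eqref{TS} with the same data. From now on the unknowns are those of \eqref{MF}.

\subsection{Reformulation (I): the warm stage}
Fix $B\ge2$ and put
\[
s=\frac{1-e^{-\nu t}}\nu,\qquad b=e^{\nu t}=\frac1{1-\nu s},\qquad s_1=\frac1{2\nu},\qquad S=\frac{1-B^{-1}}\nu .
\]
Thus $t\le T$ corresponds to $s\le S$, and $s_1\le S<2s_1$. For $\nu=0$ we set $s=t$, $b=1$ and $s_1=S=\infty$. With $a=bv$, define
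\begin{gather*}
f(t,x,v)=b^d\big(f_*(a)+g(s,x-sa,a)\big),\\
M=m-m_*,\qquad U=bu,\qquad N=n-n_*,\qquad J=bj-\int vf_*\,dv.
\end{gather*}
Then
\begin{equation}\label{trace}
\hat N_k(s)=\hat g_k(s,ks),\qquad\hat J_k(s)=i\nb_\eta\hat g_k(s,ks).
\end{equation}
For a vector field $E(s,x)$ of mean zero, define $\cT[E,g]$ by
\[
\widehat{\cT[E,g]}_k(s,\eta)=-i\sum_{l\ne0}\int_0^s\hat E_l(\tau)\cdot(\eta-k\tau)\,\hat g_{k-l}(\tau,\eta-l\tau)\,d\tau.
\]
Since $\pa_s=b\pa_t$, the system \eqref{MF} becomes
\begin{equation}\label{warm}
\begin{cases}
\pa_sM+m_*\nb\cdot U=-\nb\cdot(MU),\\
\pa_sU+\nb\big(\frac12|U|^2+b^2H(\vr)\big)=\nu b(U-\bar U)+\nu b\dfrac{J-nU}m,\\
g=g_{\rm in}+\cT[E,f_*+g],\qquad E=-b^2\nb p(\vr)+\nu b(U-\bar U).
\end{cases}
\end{equation}
Here $\vr=(m_*+M)/(\al_*-N)$ and $g_{\rm in}=f_{\rm in}-f_*$. The linear parts of the pressure and of the force are
\[
P=\frac{c^2}{\al_*}(M+\vr_*N),\qquad E^{\rm lin}=-b^2\nb P+\nu b(U-\bar U).
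\]

\subsection{Reformulation (II): the cold stage}\label{sec-cold}
Let $d=1$ and $\nu>0$. Whenever we discuss the cold stage, $t$ and $x$ stand for $\nu(t-T)$ and $\nu x$. Then \eqref{MF} holds with drag coefficient $1$ on $\R/2\pi\nu\mathbb Z$. We use the normalized measure on this circle. Its frequencies lie in $\K=\nu^{-1}\mathbb Z$. Put
\[
\beta(t)=B^{-1}e^{-t},\qquad\Gamma(z,a)=f_*(a)+g(S,z/\nu,a)=\sum_{l\in\K}\Gamma_l(a)e^{ilz}.
\]

The droplets with label $a$ have velocity $\beta a+w(t,x,a)$ and displacement $y(t,x,a)$ from the free flow, where
\begin{equation}\label{wy}
\begin{cases}
w_t+\beta aw_x+w=\cF-ww_x,\\
y_t+\beta ay_x=w(1-y_x),
\end{cases}\qquad w|_{t=0}=y|_{t=0}=0 .
\end{equation}
Indeed, along $\dot x=\beta a+w$ we have $\ddot x=\cF-\dot x$, and $x-(1-\beta)a-y$ is constant. So, as long as $|y_x|<1$, the solution of the kinetic equation has moments
\begin{equation}\label{mom}
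\int v^hf\,dv=\int_\R\Gamma\big(x-(1-\beta)a-y,a\big)(1-y_x)(\beta a+w)^h\,da,\qquad h=0,1,2.
\end{equation}
Let $\Pi$ denote the right-hand side for $h=2$. The first two moment equations are
\begin{equation}\label{nj}
n_t+j_x=0,\qquad j_t+\Pi_x=n\cF-j.
\end{equation}

We take as fluid unknown $V=(r,q,u)$, where $r=\vr-\vr_\infty$ and $q=\al u+j$ is the total volume flux. We also write $\theta=q-u=j-nu$ and $\tilde n=n-\bar n$. From \eqref{MF} and \eqref{nj},
\begin{equation}\label{cold}
\begin{cases}
r_t+ur_x+\frac\vr\al q_x=-\overline{\al r},\\
q_t+\big(\frac\al\vr+n\big)p(\vr)_x+\al uu_x-uj_x+\Pi_x=\big(\frac1\vr-1\big)\theta-\bar u,\\
u_t+uu_x+\frac1\vr p(\vr)_x=\frac\theta{\al\vr}-\bar u,\\
n_t+j_x=0,\qquad j=q-\al u.
\end{cases}
\end{equation}
The term $\overline{\al r}$ vanishes for true solutions. It has been added to damp the mean of $r$ in the approximations below. The first three equations have the form
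\begin{equation}\label{Veq}
V_t+\mathbf a(n)V_x+\mathbf dV=Q_0+Q_1-(0,\Pi_x,0),
\end{equation}
where, with $c_\infty^2=p'(\vr_\infty)$,
\begin{align*}
\mathbf a(n)V&=\Big(\frac{\vr_\infty}\al q,\ \Big(\frac\al{\vr_\infty}+n\Big)c_\infty^2r,\ \frac{c_\infty^2}{\vr_\infty}r\Big),\\
\mathbf dV&=\Big(\bar\al\bar r,\ \Big(1-\frac1{\vr_\infty}\Big)\theta+\bar u,\ -\frac\theta{\bar\al\vr_\infty}+\bar u\Big).
\end{align*}
The remainder $Q_0$ contains no derivative. It is at least quadratic in $(\tilde n,V)$ and vanishes at $V=0$. The remainder $Q_1$ is a finite sum of terms $\Phi\,\pa_x\Psi$, where $\Phi$ and $\Psi$ are analytic functions of $(n,V)$ that \emph{both} vanish at $V=0$. This last property is the reason for the choice of $V$.

\section{Proof of the main theorems}
In this section we state the two main propositions and deduce the theorems from them.

\subsection{The warm stage}
Let $\sigma=d+5$. For a constant $\lambda_1\in(0,\lambda_0/4]$, fixed in Section \ref{sec-dens}, define
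\[
\Lambda(s)=\lambda_1\big(1+(1+s)^{-1/2}\big)\min\Big\{1,\frac{1+s_1}{1+s}\Big\},\qquad
W(s,k,\eta)=e^{\Lambda(s)\la k,\eta\ra}\la k,\eta\ra^\sigma,
\]
and $W_k(s)=W(s,k,ks)$. For $s\le S$,
\begin{equation}\label{Lam}
\tfrac12\lambda_1\le\Lambda\le2\lambda_1,\qquad-\Lambda'\ge\tfrac14\lambda_1(1+s)^{-3/2}.
\end{equation}
On functions whose Fourier transforms are continuous, together with the $\eta$-derivatives involved, we use the norms
\begin{align*}
\|\phi\|_\cX&=\sup_{s\le S,\,k}W_k(s)|\hat\phi_k(s)|,\\
\|g\|_\cY&=\sup_{s\le S,\,k,\,\eta}\frac{W(s,k,\eta)}{\min\{1+s,\la k,\eta\ra\}}|\hat g_k(s,\eta)|_*+\sup_{s\le S,\,k}W_k(s)|\hat g_k(s,ks)|_* .
\end{align*}

\begin{prop}\label{prop-warm}
Under the hypotheses of either theorem, one can choose $\lambda_1$, independent of $B$ and $\nu$, so that the following holds. For each $B\ge2$ there are $\eps_B,C_B>0$, independent of $\nu$, such that for $\eps\le\eps_B$ the system \eqref{warm} has a solution on $[0,S]$ with
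\[
\|(M,U,N,J,\vr-\vr_*)\|_\cX+\|g\|_\cY\le C_B\eps .
\]
\end{prop}

In particular, after enlarging $C_B$,
\begin{gather}
|\hat\vr_k|+|\hat u_k|+|\hat n_k|+|\hat j_k|\le C_B\eps\,e^{-\lambda_1|k|(1+s)/2}\quad(k\ne0),\label{w1}\\
|\hat g_k(s,\eta)|_*\le C_B\eps\,e^{-\lambda_1\la k,\eta\ra/2}.\label{w2}
\end{gather}

\subsection{Bootstrap in the cold stage}
Put $\lambda_*=\lambda_1/4$ and $R_0=\lambda_*/8$. Let $\Omega=\{a\in\mathbb C:|\IM a|\le\lambda_*\}$. For a rate $\gamma\in(0,\frac12]$, define
\[
R(t)=R_0e^{-\gamma t},\qquad\mathsf e_k=\exp\big(R\la k\ra+R_0\nu^{-1}\mathbf 1_{k\ne0}\big),\qquad
|\phi|_\mu^2=\sum_{k\in\K}\la k\ra^{2\mu}\mathsf e_k^2|\hat\phi_k|^2 .
\]
Let $A$ be the Fourier multiplier with symbol $A_k=\la k\ra^2\mathsf e_k$. Appendix \ref{app} collects product and commutator estimates for these norms, uniform in $\nu$ and $t$.

Since $S\ge1/(2\nu)$, the bound in \eqref{w1} at $s=S$ is at most $C_B\eps e^{-\lambda_*|k|}$ in the rescaled frequency $k\in\K$. Also $\mathsf e_k\le e^{R_0+2R_0|k|}$. Hence Proposition \ref{prop-warm} gives, with $\eps_1=C_B'\eps$,
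\begin{equation}\label{data}
|V(0)|_2+|\tilde n(0)|_2\le\eps_1,\qquad
|\Gamma_l(a)-\mathbf 1_{l=0}f_*(a)|\le\eps_1\la a\ra^{-4}\quad(a\in\Omega).
\end{equation}
The functions $\Gamma_l$ are holomorphic near $\Omega$, and $|f_*(a)|\le C\la a\ra^{-4}$ on $\Omega$.

Let $\mathbb P_L$ be the projection onto $|k|\le L$. The \emph{regularized system} consists of \eqref{Veq}, the equation for $n$, and \eqref{wy} for all $a\in\Omega$, with three changes:
\begin{itemize}
\item every $\pa_x$, including those in $\cF$ and $\Pi$, is replaced by $\mathbb P_L\pa_x$;
\item $\mathbf d$ is replaced by $\mathbf d+1-\mathbb P_L$;
\item $\mathbb P_L$ is applied to the right-hand side of the equation for $y$.
\end{itemize}
We consider solutions for which $w$ and $y$ are continuous on $\Omega$ and holomorphic in its interior. For $\ka(t)=\ka_0e^{-\gamma t}$, set
\[
\mathcal N(t)=\ka^{-3}|V|_2+|\tilde n|_2+\sup_{a\in\Omega}\big(\ka^{-2}|w|_2+|y|_3\big).
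\]

\begin{prop}\label{prop-cold}
Under the hypotheses of Theorem \ref{thm1}, there are $\gamma,\delta_0,\ka_0\in(0,\frac12]$ and $C>0$, independent of $\nu$ and $L$, with the following property. Take $B=\ka_0^{-2}$ and $\eps$ small, independently of $\nu$ and $L$. If a solution of the regularized system satisfies
\begin{equation}\label{boot}
\mathcal N(t)\le\delta_0\qquad\text{on }[0,t^*],
\end{equation}
then $\mathcal N(t)\le C\eps$ on $[0,t^*]$. The constant $C$ does not depend on $t^*$.
\end{prop}

\subsection{Proof of Theorem \ref{thm1}}
Fix $B$ as in Proposition \ref{prop-cold}. Proposition \ref{prop-warm} provides the solution up to time $T$.

\emph{Step 1: the regularized system.} Fix $L$, and freeze the weight $\mathsf e_k$ at a time $t_0$. The terms $\beta a\mathbb P_L\pa_x$ generate propagators of norm at most $e^{L(t-t_0)}$, uniformly in $a\in\Omega$. By Appendix \ref{app} and formula \eqref{contour} below, all other terms are Lipschitz near zero for the norm $|V|_2+|\tilde n|_2+\sup_\Omega(|w|_2+|y|_3)$. Duhamel's formula and Picard iteration therefore give a solution beyond $t_0$, for a time that depends only on $L$ and $\delta_0$.

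Since $R$ decreases strictly, all norms $|\cdot|_\mu$ of this solution are finite for $t>t_0$. This justifies the energy estimates of Section \ref{sec-en}. By continuity and Proposition \ref{prop-cold}, the solution is global and $\mathcal N\le C\eps$.

\emph{Step 2: the limit $L\to\infty$.} On compact time intervals $R$ is bounded below. By the Arzel\`a--Ascoli theorem, a subsequence converges with all its $x$-derivatives, locally uniformly in $t$ and in the interior of $\Omega$. Dominated convergence applies to $\Pi$. The limit solves \eqref{wy} and \eqref{cold}, and obeys the same bounds for real $a$.

Let $f$ solve the linear kinetic equation with the resulting force $\cF$, starting from the distribution at time $T$. It is nonnegative and analytic. By \eqref{mom}, its second moment is $\Pi$, so its first two moments solve \eqref{nj}. The last three lines of \eqref{cold} show that $(n,j)$ also solves \eqref{nj}. The differences $(n',j')$ are analytic in $x$, vanish initially, and satisfy
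\[
n'_t+j'_x=0,\qquad j'_t+j'=\cF n'.
\]
They vanish by Cauchy--Kovalevskaya uniqueness.

The first line of \eqref{cold} now reads $m_t+(mu)_x=-\al\,\overline{\al r}$. Averaging gives $\frac d{dt}\overline{\al r}=-\bar\al\,\overline{\al r}$, so $\overline{\al r}=0$ for all time. We have thus solved \eqref{MF}.

\emph{Step 3: decay.} Return to the original $t$ and $x$. For $t\le T$, estimates \eqref{LD1} and \eqref{LD2} follow from \eqref{w1}, because $s\ge\frac12\min\{t,1/\nu\}$ and $e^{\nu t}\le B$. Here we use that $\vr_\infty$ is a weighted average of $\vr$, so that $\|\vr-\vr_\infty\|_{L^\infty}\le2\|\vr-\bar\vr\|_{L^\infty}$. For $t\ge T$, they follow from
\[
\|\phi-\bar\phi\|_{L^\infty}\le Ce^{-R_0/\nu}|\phi|_2,\qquad|V|_2\le C\eps e^{-3\gamma\nu t},\qquad|\tilde n|_2\le C\eps.
\]
Both estimates are unchanged by \eqref{frame}.

By \eqref{w2} and \eqref{mom}, $\iint v^2f\le Ce^{-4\gamma\nu t}$. Also $|\bar u|\le C\eps e^{-3\gamma\nu t}$. Hence $X'$ converges to a limit $u'$, with $|X'-u'|\le C\eps e^{-3\gamma\nu t}$, and $X-u't$ converges too. This gives \eqref{mono} with $u'$ in place of $u_\infty$, and conservation of momentum shows that $u'=u_\infty$. Finally, $\|\pa_tn\|_{L^\infty}=\|\pa_xj\|_{L^\infty}$ is integrable in time, so $n$ converges uniformly in the moving frame. \qed

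\subsection{Proof of Theorem \ref{thm2}}
Now $S=\infty$ and $X=0$. Proposition \ref{prop-warm} gives the global solution and the decay \eqref{w1}. Differentiate the last line of \eqref{warm} in time. With $Z_1=\la l,lt\ra$ and $Z_2=\la k-l,\eta-lt\ra$,
\[
|\pa_t\hat g_k(t,\eta)|_*\le C\eps\sum_{l\ne0}|l|(1+t)Z_2\,e^{-\lambda_1(Z_1+Z_2)/2}
\le C\eps\,e^{-\lambda_1\la k,\eta\ra/4}e^{-\lambda_1t/8}.
\]
Integration in time gives the scattering statement. \qed

\section{Estimates on the distribution function}
The next lemma contains all the nonlinear kinetic interactions of the warm stage.

\begin{lem}\label{lem-echo}
There is $C=C(d,\lambda_1)$ such that $\|\cT[E,g]\|_\cY\le C\big\||\nb|^{-1}E\big\|_\cX\|g\|_\cY$.
\end{lem}

\begin{proof}
Normalize both norms on the right to $1$, and put
\[
Z=\la k,\eta\ra,\qquad Z_1=\la l,l\tau\ra,\qquad Z_2=\la k-l,\eta-l\tau\ra,\qquad\xi=|\eta-k\tau|.
\]
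Then $Z\le Z_1+Z_2$, $Z_1\ge|l|(1+\tau)$ and $1+\xi\le(1+\tau)Z_2$. By the Leibniz rule,
\[
W(s,k,\eta)\big|\widehat{\cT[E,g]}_k(s,\eta)\big|_*\le C\sum_{l\ne0}\int_0^s|l|(1+\xi)\min\{1+\tau,Z_2\}\frac{Z^\sigma}{Z_1^\sigma Z_2^\sigma}\,\Delta\,d\tau,
\]
where $\Delta=e^{-(\Lambda(\tau)-\Lambda(s))Z}\le1$. We must bound the right-hand side by $C\min\{1+s,Z\}$ in general, and by $C$ when $\eta=ks$.

\emph{Low-high interactions: $Z_1\le Z_2$.} Here $Z\le2Z_2$, so the integrand is at most $C|l|^{1-\sigma}(1+\tau)^{2-\sigma}Z\Delta$. By \eqref{Lam}, the contribution is at most
\[
C\int_0^s(-\Lambda'(\tau))Z\Delta\,d\tau\le C.
\]

\emph{High-low interactions: $Z_1>Z_2$.} Here $Z\le2Z_1$, so the integrand is at most $C|l|(1+\xi)Z_2^{1-\sigma}\Delta$. We shall use
\begin{equation}\label{res}
\sum_{l\ne0}\int_\R|l|Z_2^{3-\sigma}d\tau\le C\sum_l\la k-l\ra^{4-\sigma}\le C.
\end{equation}
Since $1+\tau\le1+s$ and $1+\tau\le Z_1\le Z+Z_2\le2ZZ_2$, we have $1+\xi\le2\min\{1+s,Z\}Z_2^2$. With \eqref{res}, this gives the general bound.

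Now let $\eta=ks$, so that $\xi=|k|(s-\tau)$. By \eqref{res}, it suffices to show that $(1+\xi)\Delta\le CZ_2$. This is clear if $\xi\le Z_2$. If $\xi>Z_2$, then $k\ne0$ and $l\ne k$, and so
\[
Z_2\ge1+|(k-l)\tau+k(s-\tau)|\ge1+\tau-\xi .
\]
Hence $1+s\le1+\tau+\xi\le3\xi$. As $Z\ge|k|(1+s)$, \eqref{Lam} gives
\[
(\Lambda(\tau)-\Lambda(s))Z\ge\tfrac14\lambda_1\xi(1+s)^{-1/2}\ge\tfrac14\lambda_1\sqrt{\xi/3}.
\]
Thus $(1+\xi)\Delta\le C$.
\end{proof}

\section{Density estimates}\label{sec-dens}
We now solve the linear part of \eqref{warm}, and prove Proposition \ref{prop-warm}.

\subsection{The Penrose condition}
\begin{lem}\label{lem-pen}
Let $\varphi$ be the marginal of $f_*$ in the direction $\omega$. If $v\varphi'(v)<0$ for $v\ne0$, then $D_b(\zeta,\omega)\ne0$ for all $b\ge1$ and $\RE\zeta\ge0$.
\end{lem}

\begin{proof}
We have $D_b(0,\omega)=\al_*$. Put $z=i\zeta$. For $\IM z>0$, the integral in $D_b$ equals $-\int\varphi'(v)(v-z)^{-1}dv$. Since $\int\varphi'=0$,
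\[
-\frac{D_b}z=\frac{\al_*z}{b^2c^2}-\frac{\al_*}z+\vr_*\int\frac{-v\varphi'(v)}{v-z}\,dv .
\]
Each term on the right has positive imaginary part. At real $z\ne0$, the imaginary part of the boundary value is $-\pi\vr_*z\varphi'(z)>0$.
\end{proof}

\subsection{The linear propagator}
Let $\mathcal B$ be the space of triples $(M,U,\psi)\in\mathbb C^2\times C^1[0,\infty)$ such that $e^{\lambda_0\xi/2}(\psi,\psi')\to0$ as $\xi\to\infty$, with the weighted supremum norm. With $P=\frac{c^2}{\al_*}(M+\vr_*\psi(0))$, define
\begin{align*}
\mathcal L_{b,\omega}(M,U,\psi)&=\Big(-im_*U,\ -\frac{ib^2}{\vr_*}P,\ \psi'-b^2P\,\xi\hat f_*(\xi\omega)\Big),\\
\mathcal M_\omega(M,U,\psi)&=\Big(0,\ U+\frac{i\psi'(0)-n_*U}{m_*},\ -iU\xi\hat f_*(\xi\omega)\Big).
\end{align*}
For $k\ne0$ and $\omega=k/|k|$, let $\mathcal U_k(s,\tau)$ be the propagator of $|k|\mathcal L_{b(s),\omega}+\nu b(s)\mathcal M_\omega$. It exists because this operator is a bounded perturbation, continuous in $s$, of the generator of the left shift in $\xi$.

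\begin{lem}\label{lem-prop}
For each $B\ge2$ there are $C_B,\delta_B>0$, independent of $k$ and $\nu$, such that
\[
\|\mathcal U_k(s,\tau)\|\le C_Be^{-\delta_B|k|(s-\tau)}\qquad\text{if }0\le\tau\le s\text{ and }b(s)\le B.
\]
\end{lem}

\begin{proof}
We use two facts on $C_0$-semigroups \cite[Proposition IV.2.12 and Corollary IV.2.11]{EN}. A compact perturbation of the generator does not change the essential growth bound. A semigroup with negative essential growth bound is exponentially stable if its generator has no eigenvalue with $\RE\zeta\ge0$.

The operator $\mathcal L_{b,\omega}$ is a finite rank perturbation of $(M,U,\psi)\mapsto(0,0,\psi')$, whose essential growth bound is at most $-\lambda_0/2$. An eigenvector with eigenvalue $\zeta$, $\RE\zeta\ge0$, satisfies
\[
\zeta^2M=-\al_*b^2P,\qquad\psi(\xi)=-b^2P\int_\xi^\infty e^{-\zeta(\xi'-\xi)}\xi'\hat f_*(\xi'\omega)\,d\xi'.
\]
The definition of $P$ then gives $D_b(\zeta,\omega)P=0$. By Lemma \ref{lem-pen}, or by \eqref{Pen} when $\nu=0$ and $b=1$, we get $P=0$. It follows in turn that $\psi=0$, $M=0$ and $U=0$. So the semigroup is exponentially stable.

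Exponential stability persists under small bounded perturbations, and $(b,\omega)$ ranges over a compact set. Hence the stability constants are uniform, and there is $r_0$ with $\|e^{r_0\mathcal L_{b,\omega}}\|\le\frac14$ on this set.

Since $b'=\nu b^2$, on a time interval of length $r_0/|k|$ the generator differs from a frozen operator $|k|\mathcal L_{b,\omega}$ by at most $C_B(1+r_0)\nu$. There is therefore $c_B>0$ such that, if $\nu\le c_B|k|$, the propagator over such an interval has norm at most $\frac12$. Iteration proves the claim in this case. If $\nu>c_B|k|$, then $|k|s\le|k|/\nu\le1/c_B$, and Gr\"onwall's inequality suffices.
\end{proof}

We now fix $\lambda_1=\frac14\min\{\lambda_0,\delta_2\}$, where $\delta_2$ is the rate for $B=2$. The function $(1+s)\Lambda(s)$ has slope at most $2\lambda_1$ on $[0,s_1]$, where $b\le2$. It decreases on $[s_1,S]$. Therefore
\[
\frac{W_k(s)}{W_k(\tau)}\le\big(1+|k|(s-\tau)\big)^\sigma\exp\Big(2\lambda_1|k|\,\big|[\tau,s]\cap[0,s_1]\big|\Big).
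\]
Apply Lemma \ref{lem-prop} with rate $\delta_2$ before $s_1$, and with rate $\delta_B$ after $s_1$. For some $\delta_B'>0$,
\begin{equation}\label{wprop}
W_k(s)\|\mathcal U_k(s,\tau)\|\le C_Be^{-\delta_B'|k|(s-\tau)}W_k(\tau).
\end{equation}

\subsection{The linear system with sources}
\begin{lem}\label{lem-lin}
Let $F_1,F_2,F_3\in\cX$ and $G\in\cY$. The system
\[
\begin{cases}
\pa_sM+m_*\nb\cdot U=\nb\cdot F_1,\\
\pa_sU+\dfrac{b^2}{\vr_*}\nb P-\nu b(U-\bar U)-\nu b\dfrac{J-n_*U}{m_*}=\nb F_2+\nu F_3,\\
g=\cT[E^{\rm lin},f_*]+G,
\end{cases}
\]
with \eqref{trace} and the given initial values of $M$ and $U$, has a unique solution, and
\[
\|(M,U)\|_\cX+\|g\|_\cY\le C_B\big(\eps+\|(F_1,F_2,F_3)\|_\cX+\|G\|_\cY\big).
\]
\end{lem}

\begin{proof}
Let $I$ be the quantity in parentheses on the right. Since $\Lambda\le\lambda_0/2$, we have $f_*\in\cY$, and $W_k(0)|(\hat M_k,\hat U_k)(0)|\le C\eps$.

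For $k=0$, we have $\hat g_0=\hat G_0$, the mean $\bar M$ is constant, and
\[
\pa_s\bar U=\nu b(\bar J-n_*\bar U)/m_*+\nu\bar F_3.
\]
As $\nu s\le1$, these means are bounded by $C_BI$.

For $k\ne0$, the vector $\hat U_k$ is parallel to $\omega=k/|k|$. Put
\[
\psi(s,\xi)=\widehat{\cT[E^{\rm lin},f_*]}_k(s,ks+\xi\omega),\qquad\xi\ge0 .
\]
Then $\psi(0,\cdot)=0$, and $\pa_s\psi=|k|\pa_\xi\psi-i(\omega\cdot\hat E_k^{\rm lin})\,\xi\hat f_*(\xi\omega)$ in the mild sense. Moreover,
\[
\hat N_k=\psi(s,0)+\hat G_k(s,ks),\qquad\omega\cdot\hat J_k=i\pa_\xi\psi(s,0)+i\omega\cdot\nb_\eta\hat G_k(s,ks).
\]
So the system is equivalent to
\[
\pa_sY=\big(|k|\mathcal L_{b,\omega}+\nu b\mathcal M_\omega\big)Y+\Sigma,\qquad Y=(\hat M_k,\omega\cdot\hat U_k,\psi),
\]
where $\Sigma$ is determined by the sources and $W_k\|\Sigma\|_{\mathcal B}\le C_B|k|I$. By Duhamel's formula and \eqref{wprop},
\[
W_k(s)\|Y(s)\|_{\mathcal B}\le C_BI\Big(1+\int_0^s|k|e^{-\delta_B'|k|(s-\tau)}d\tau\Big)\le C_BI .
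\]
This bounds $M$, $U$, $N$ and $|\nb|^{-1}E^{\rm lin}$ in $\cX$. Lemma \ref{lem-echo} then bounds $g$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-warm}}
We have $W_k\le CW_lW_{k-l}(\la l\ra^{-\sigma}+\la k-l\ra^{-\sigma})$, so $\cX$ is an algebra, with constants independent of $\nu$. The system \eqref{warm} is that of Lemma \ref{lem-lin}, with
\begin{gather*}
F_1=-MU,\qquad F_2=-\tfrac12|U|^2-b^2\Big(H(\vr)-H(\vr_*)-\frac P{\vr_*}\Big),\\
F_3=b\Big(\frac{J-nU}m-\frac{J-n_*U}{m_*}\Big),\qquad G=g_{\rm in}+\cT[E-E^{\rm lin},f_*]+\cT[E,g].
\end{gather*}
Here $E-E^{\rm lin}=-b^2\nb(p(\vr)-P)$, $\|g_{\rm in}\|_\cY\le C\eps$, and $\|(N,J)\|_\cX\le C\|g\|_\cY$.

By the algebra property and Lemma \ref{lem-echo}, the quantities $F_1,F_2,F_3$ and $G-g_{\rm in}$ are analytic functions of $(M,U,g)\in\cX\times\cX\times\cY$ near the origin, and they vanish there to second order. On a small ball of radius $\delta$, they have size $C_B\delta^2$ and Lipschitz constant $C_B\delta$. Lemma \ref{lem-lin} therefore defines a contraction on a ball of radius $C_B\eps$. Its fixed point is the required solution. \qed

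\section{Energy estimates in the cold stage}\label{sec-en}
We prove Proposition \ref{prop-cold}. Assume \eqref{boot}, and write $\pa_x$ for $\mathbb P_L\pa_x$. We take $\eps$ so small that $\eps_1\le1$, that $(\bar n,\vr_\infty)$ is close to $(n_*,\vr_*)$, and that $|\vr_\infty-1|\ge\frac12|\vr_*-1|$. Until the last paragraph of this section, \emph{the constants $C$ do not depend on $\ka_0$}, and so not on $B$. Put
\[
\mathsf V=\ka^{-3}V,\qquad\mathsf w=\ka^{-2}w,\qquad K=\gamma R_0/\ka_0 .
\]
Then $-\dot R=\gamma R=K\ka$. Also $\beta\le\ka^2\le1$, because $B=\ka_0^{-2}$ and $\gamma\le\frac12$.

\subsection{The kinetic pressure}
Let $\mathcal C$ be the union of the lines $\IM a=\pm\lambda_*$, with the finite measure $d\pi=\la a\ra^{-2}|da|$.

\begin{lem}\label{lem-Pi}
If $\delta_0$ is small, then
\[
|\Pi_x|_{3/2}\le C\ka^4\Big(\eps_1+\int_{\mathcal C}\big(|\mathsf w|_{5/2}+|y|_{7/2}\big)\,d\pi\Big).
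\]
\end{lem}

\begin{proof}
Expand $\Gamma$ in \eqref{mom}. In the $l$th term, move the contour to the line $\mathcal C_l\subset\mathcal C$ on which $l\IM a\le0$; either line will do for $l=0$. This gives
\begin{equation}\label{contour}
\Pi=\sum_{l\in\K}\int_{\mathcal C_l}\Gamma_l(a)e^{il(x-(1-\beta)a)}\Theta_l\,da,\qquad\Theta_l=e^{-ily}(1-y_x)(\beta a+w)^2 .
\end{equation}
On $\mathcal C_l$ we have $|e^{-il(1-\beta)a}|\le e^{-\lambda_*|l|/2}$. Multiplication by $e^{ilx}$ has norm at most $C\la l\ra^{5/2}e^{\lambda_*|l|/4}$ for $|\cdot|_{5/2}$. Next,
\[
\Theta_l-\beta^2a^2=(2\beta aw+w^2)e^{-ily}(1-y_x)+\beta^2a^2\big(e^{-ily}(1-y_x)-1\big).
\]
Use \eqref{prod}, $\beta+|w|_2\le2\ka^2$, $|y|_3\le\delta_0$, and the power series of $e^{-ily}$. We obtain
\[
|\Theta_l-\beta^2a^2|_{5/2}\le C\la a\ra^2\la l\ra e^{C\delta_0|l|}\ka^4\big(|\mathsf w|_{5/2}+|y|_{7/2}\big).
\]
For $C\delta_0\le\lambda_*/8$, the sum over $l\in\K$ converges uniformly in $\nu$, and \eqref{data} gives the integral in the statement. It remains to consider $\beta^2a^2$ in place of $\Theta_l$. The term $l=0$ is then independent of $x$, and the others contribute at most $C\eps_1\ka^4$.
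\end{proof}

\subsection{The acoustic energy}
Define the positive symmetric matrix $\mathbf S(n)$ by
\[
\mathbf S(n)V\cdot V=\frac{\al c_\infty^2}{\vr_\infty}r^2+\al\vr_\infty u^2+\frac{(q-\al u)^2}n .
\]
A direct computation gives
\begin{equation}\label{symm}
\mathbf S(n)\mathbf a(n)V\cdot V'=c_\infty^2(qr'+rq').
\end{equation}
Thus $\mathbf S(n)\mathbf a(n)$ is symmetric \emph{and independent of $n$}.

\begin{lem}\label{lem-SK}
There are $\delta,c_0>0$ and Hermitian forms $\mathcal K_k$, with $\mathcal K_0=0$ and $|\mathcal K_k(\hat V_k)|\le C\delta|\hat V_k|^2/\la k\ra$, such that solutions of
\[
V_t+\mathbf a(\bar n)V_x+(\mathbf d+1-\mathbb P_L)V=0
\]
satisfy
\[
\frac d{dt}\Big(\tfrac12\mathbf S(\bar n)\hat V_k\cdot\overline{\hat V_k}+\mathcal K_k(\hat V_k)\Big)\le-c_0|\hat V_k|^2\qquad(k\in\K).
\]
One may take $\delta$ as small as desired, with $c_0$ depending on $\delta$.
\end{lem}

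\begin{proof}
For $k=0$, the derivative of the first term is
\[
-\frac{\bar\al^2c_\infty^2}{\vr_\infty}\bar r^2-\frac{\bar\theta^2}{\bar n}-\bar\theta\bar u-(\bar\al\vr_\infty+\bar n)\bar u^2,
\]
which is negative definite. For $k\ne0$, the operators $\mathbf a(\bar n)\pa_x$ and $\mathbf d$ contribute $-|\hat\theta_k|^2/\bar n$. If $|k|>L$, the added damping suffices, and we take $\mathcal K_k=0$.

Let $0<|k|\le L$, so that $|k|\ge1$, and drop the hats. Then
\[
\theta_t=-ikc_1r+O(|\theta|),\qquad r_t=-ikc_2q,\qquad q_t=-ikc_3r+O(|\theta|),
\]
where $c_2,c_3>0$ and $c_1=\bar n(\vr_\infty-1)c_\infty^2/\vr_\infty\ne0$. With $^*$ denoting complex conjugation, take
\[
\mathcal K_k=\delta\RE\frac{\theta r^*}{ikc_1}+\delta^{3/2}\RE\frac{rq^*}{ik}.
\]
Its derivative is at most
\[
-\delta|r|^2-c_2\delta^{3/2}|q|^2+c_3\delta^{3/2}|r|^2+C\delta|\theta|(|r|+|q|).
\]
Add $-|\theta|^2/\bar n$ and apply Young's inequality, with $\delta$ small.
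\end{proof}

Define
\[
\mathcal E=\tfrac12\la\mathbf S(n)AV,AV\ra_{L^2}+\sum_kA_k^2\,\mathcal K_k(\hat V_k).
\]
For small $\delta$ and $\delta_0$, this is comparable to $|V|_2^2$. We differentiate it using \eqref{Veq}. In the estimates below, multiplication by $\mathbf S(n)-\mathbf S(\bar n)$ has norm at most $C\delta_0$ on $L^2$ and on $H^{1/2}$.

\emph{The weight.} Since $\dot A_k=-\gamma R\la k\ra A_k$, the terms containing $\dot A$ are at most $-c'\gamma R|V|_{5/2}^2$, with $c'>0$, once $\delta$ and $\delta_0$ are small. We now fix $\delta$.

\emph{The principal part.} By \eqref{symm}, $\la\mathbf S(n)\mathbf a(n)\pa_xAV,AV\ra=0$. What remains is the commutator $\la[A,\mathbf a(n)-\mathbf a(\bar n)]V_x,\mathbf S(n)AV\ra$. By \eqref{comm}, it is bounded by $C\delta_0(|V|_2^2+R|V|_{5/2}^2)$.

\emph{The damping.} The constant coefficient terms give $-c_0|V|_2^2$, by Lemma \ref{lem-SK}. Replacing $\mathbf S(n)$ by $\mathbf S(\bar n)$ in the damping term costs $C\delta_0|V|_2^2$. So does replacing $\mathbf a(n)$ by $\mathbf a(\bar n)$ in the derivative of $\mathcal K_k$, because $\mathcal K_k$ gains one derivative.

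\emph{The lower order terms.} We have $\|n_t\|_{L^\infty}\le C|V|_2$ and $|Q_0|_2\le C\delta_0|V|_2$. So $\pa_t\mathbf S(n)$ and $Q_0$ cost $C\delta_0|V|_2^2$.

\emph{The remaining sources.} They cost $C|V|_{5/2}(|Q_1|_{3/2}+|\Pi_x|_{3/2})$. The structure of $Q_1$ and \eqref{compo} give
\[
|Q_1|_{3/2}\le C|V|_2\big(|V|_{5/2}+|V|_2|\tilde n|_{5/2}\big)\le C\ka^6\big(|\mathsf V|_{5/2}+|\tilde n|_{5/2}\big).
\]

Now fix $\gamma\le\frac12$ so that $12\gamma\mathcal E\le c_0|V|_2^2$. Then fix $\delta_0$ so that all the terms with a factor $\delta_0$ are absorbed. Multiplying by $\ka^{-6}$ and using Lemma \ref{lem-Pi}, we obtain
\begin{multline}\label{E1}
\frac d{dt}(\ka^{-6}\mathcal E)+\frac{c'}2K\ka|\mathsf V|_{5/2}^2\\
\le C\ka\Big(\eps_1^2+|\mathsf V|_{5/2}^2+|\tilde n|_{5/2}^2+\int_{\mathcal C}\big(|\mathsf w|_{5/2}^2+|y|_{7/2}^2\big)d\pi\Big).
\end{multline}

\subsection{The droplet variables}
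Since $|j|_{5/2}\le C\ka^3(|\mathsf V|_{5/2}+|\tilde n|_{5/2})$, the equation for $n$ gives
\begin{equation}\label{E2}
\frac12\frac d{dt}|\tilde n|_2^2+K\ka|\tilde n|_{5/2}^2\le C\ka\big(|\mathsf V|_{5/2}^2+|\tilde n|_{5/2}^2\big).
\end{equation}

Fix $a\in\Omega$. The operator $\beta(\RE a)\pa_x$ is skew-adjoint. So the drift in \eqref{wy} contributes at most $\ka^2|w|_{5/2}^2$ to the $|\cdot|_2$ estimate for $w$, and at most $\ka^2|y|_{7/2}^2$ to the $|\cdot|_3$ estimate for $y$, however large $a$ is. By \eqref{prod} and \eqref{compo},
\[
|\cF-ww_x|_{3/2}\le C\ka^3\big(|\mathsf V|_{5/2}+|\mathsf w|_{5/2}\big),\qquad
|w(1-y_x)|_{5/2}\le C\ka^2\big(|\mathsf w|_{5/2}+|y|_{7/2}\big).
\]
The friction term $w$ absorbs the derivative of $\ka^{-2}$, since $2\gamma\le1$. Hence
\begin{multline}\label{E3}
\frac12\frac d{dt}\big(|\mathsf w|_2^2+|y|_3^2\big)+K\ka\big(|\mathsf w|_{5/2}^2+|y|_{7/2}^2\big)\\
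\le C\ka\big(|\mathsf V|_{5/2}^2+|\mathsf w|_{5/2}^2+|y|_{7/2}^2\big).
\end{multline}

\subsection{Proof of Proposition \ref{prop-cold}}
Integrate \eqref{E3} against $d\pi$, and add \eqref{E1} and \eqref{E2}. The constants $C$ and $c'$ do not depend on $\ka_0$. We may therefore fix $\ka_0$ so small that $K=\gamma R_0/\ka_0$ absorbs every term on the right except $C\ka\eps_1^2$. This fixes $B$.

Integrate in time and use \eqref{data}. With constants that now depend on $\ka_0$,
\[
\sup_{[0,t^*]}\big(|\mathsf V|_2^2+|\tilde n|_2^2\big)+\int_0^{t^*}\ka|\mathsf V|_{5/2}^2\,dt\le C\eps_1^2 .
\]
Inserting this in \eqref{E3} gives $|\mathsf w|_2^2+|y|_3^2\le C\eps_1^2$ for every $a\in\Omega$. Thus $\mathcal N\le C\eps$. \qed

\appendix
\section{Elementary inequalities}\label{app}
We have $1\le\mathsf e_{k+l}\le\mathsf e_k\mathsf e_l$, and $\sum_{k\in\K}\la k\ra^{-2}\le C$ for $\nu\le1$. Young's convolution inequality therefore gives, uniformly in $\nu$ and $t$,
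\begin{equation}\label{prod}
|\phi\psi|_\mu\le C_\mu\big(|\phi|_1|\psi|_\mu+|\phi|_\mu|\psi|_1\big),\qquad\mu\ge0.
\end{equation}
Let $\Psi(n,V)$ be analytic and vanish at $V=0$. If $|V|_2+|\tilde n|_2$ is small, summing its power series gives
\begin{equation}\label{compo}
|\Psi|_2\le C|V|_2,\qquad|\Psi|_{5/2}\le C\big(|V|_{5/2}+|V|_2|\tilde n|_{5/2}\big).
\end{equation}

\begin{lem}
Uniformly in $\nu$, $t$ and $L$,
\begin{equation}\label{comm}
\big|\la[A,\phi]\mathbb P_L\psi_x,\chi\ra\big|\le C|\phi|_2\big(|\psi|_2\|\chi\|_{L^2}+R|\psi|_{5/2}\|\chi\|_{H^{1/2}}\big).
\end{equation}
\end{lem}

\begin{proof}
Let $l\ne0$. If $|k-l|\ge|l|/2$, then $\la k\ra+\la l\ra\le C\la k-l\ra$, so
\[
|l||A_k-A_l|\le CA_{k-l}A_l\la l\ra^{-1}.
\]
If $|k-l|<|l|/2$, then $k\ne0$ and $\la k\ra$ is comparable to $\la l\ra$. The mean value theorem gives
\[
|l||A_k-A_l|\le CA_{k-l}A_l\la k-l\ra^{-1}\big(1+R\la k\ra^{1/2}\la l\ra^{1/2}\big).
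\]
In both cases we conclude by Young's convolution inequality.
\end{proof}

\end{document}
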